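\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\def\P{{\bf P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\begin{document}

\title{Sharp lower tail asymptotics of first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study first-passage percolation on $\Z^d$, $d\ge2$, on the event that two points at distance of order $n$ are joined faster than the time constant predicts, by an amount of order $n$. In some exactly solvable planar models the geodesic is known to become diffusive on such an event. We prove that this behavior is universal. In every dimension, for every continuous weight distribution and throughout the lower tail, the conditioned geodesic converges on the scale $\sqrt n$ to a Brownian bridge. The probability of the event is asymptotic to a constant times $n^{-d/2}e^{-I}$, and the rate function $I$ is analytic and strictly convex in all non-radial directions. The proof cuts the geodesic at barriers and shows that it is regenerative under an exponential tilt.
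\end{abstract}

\noindent{\bf Keywords:} first-passage percolation, large deviations, geodesic, barrier, regenerativity.

\section{Introduction}

This paper is about unusually fast connections in first-passage percolation. We first describe the model and what is known about its lower tail, and then turn to the results.

\subsection{Notation}

Let $d\ge2$ and let the edges of $\Z^d$ carry i.i.d.\ weights $\tau_e\ge0$ with law $F$. A {\it path} is a self-avoiding nearest-neighbour path $\gamma=(\gamma_0,\ldots,\gamma_N)$, $N\ge0$. We write $|\gamma|:=N$ for its length, $X(\gamma):=\gamma_N-\gamma_0$ for its displacement, $T(\gamma)$ for the sum of its weights and $\gamma[i,j]$ for the subpath $(\gamma_i,\ldots,\gamma_j)$. The {\it passage time} $T(x,y)$ is the infimum of $T(\gamma)$ over the paths from $x$ to $y$. For a vector, $|x|$ is the $\ell^1$-norm. Let $Q_n:=[-n,n]^d\cap\Z^d$ and let $a$ be the smallest point of the support of $F$. For an overview of the model, see \cite{ADH}. Our only assumption on the weights is the following.

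\medskip\noindent{\bf A1} The law $F$ has no atoms.\medskip

\noindent By {\bf A1}, $Ee^{-L\tau_e}\to0$ as $L\to\infty$. Hence, for $L$ large enough,
\begin{equation}\label{peierls}
\sum_{\gamma:\,\gamma_0=0}Ee^{|\gamma|-LT(\gamma)}<\infty.
\end{equation}
In particular, $T(0,x)$ is almost surely attained. By {\bf A1} the minimizing path is unique; it is called the {\it geodesic} and denoted by $\Gamma(x)$.

There is a norm $\mu$, the {\it time constant}, such that $T(0,x)/\mu(x)\to1$ in probability as $|x|\to\infty$ \cite{CD,Aspects}. Counting paths as above shows that $\mu(x)>a|x|$ for $x\ne0$. For every $\delta>0$ there are $c,C>0$ such that
\begin{equation}\label{ld}
\P\big(T(0,x)\le(1-\delta)\mu(x)\big)\le Ce^{-c|x|},\quad x\in\Z^d.
\end{equation}
This bound goes back to \cite{GK,Aspects}. In the stated form, which is uniform in the direction and needs no moments, it is in \cite{Ahlberg}.

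\subsection{The lower tail and the conditioned geodesic}

Fix $\xi\in\R^d$ and $\zeta\in\R$. Let $x_n\in\Z^d$ and $t_n\in\R$ be such that
\begin{equation}\label{seq}
\sup_n|(x_n,t_n)-n(\xi,\zeta)|<\infty.
\end{equation}
We are interested in the event $\{T(0,x_n)\le t_n\}$. Its probability is eventually zero if $\zeta<a|\xi|$ and tends to one if $\zeta>\mu(\xi)$. The lower tail is the range in between.

\medskip\noindent{\bf A2} The point $(\xi,\zeta)$ belongs to ${\cal D}:=\{(\xi,\zeta): a|\xi|<\zeta<\mu(\xi)\}$.\medskip

\noindent Two questions arise: how likely is the event, and what does the geodesic look like when it occurs?

For general weights the known answers are on the exponential scale. Kesten \cite{Aspects} showed that there is a convex rate function, and Verges \cite{Verges} extended this to a large deviation principle for the whole random metric. These results rest on subadditivity, which gives neither smoothness nor strict convexity of the rate function. Without strict convexity it does not even follow that the conditioned geodesic stays within distance $o(n)$ of a straight line.

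Much more is known for exactly solvable planar last-passage models, where the corresponding event is the upper tail. Deuschel and Zeitouni \cite{DZ} showed that a long increasing subsequence concentrates around the diagonal. For exponential weights, Basu and Ganguly \cite{BG} used random matrices to prove that the conditioning changes the exponent of transversal fluctuations from $2/3$ to $1/2$. In the directed landscape, Liu \cite{Liu} obtained Gaussian one-point limits and conjectured convergence to a Brownian bridge. Ganguly, Hegde and Zhang \cite{GHZ} proved this for the directed landscape and the continuum directed polymer. All these proofs use special structure of the models. To our knowledge, it has remained open whether the same picture holds without exact solvability, or in any dimension $d\ge3$.

\subsection{Organization of the paper and main results}

We answer both questions under {\bf A1} and {\bf A2}. Theorem \ref{main1} states that the rate function $I$ is real analytic on ${\cal D}$ and that its Hessian $D^2_\xi I$ in the space variable is positive definite. Theorem \ref{main2} states that
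\[
\P\big(T(0,x_n)\le t_n\big)=(\kappa+o(1))\,n^{-d/2}e^{-I(x_n,t_n)},\qquad \kappa=\kappa(\xi,\zeta)\in(0,\infty).
\]
Theorem \ref{main3} states that on this event the deviation of the geodesic from the straight line, divided by $\sqrt n$, converges to a Brownian bridge with covariance matrix $(D^2_\xi I)^{-1}$.

The plan of the proof comes from the work of Kuljus and Lember \cite{KL} on another optimal path, the Viterbi alignment of a hidden Markov model. There, following \cite{LK}, certain patterns in the data act as {\it barriers}. At a barrier the global optimization splits into two separate problems. The optimal path can thus be built piecewise, it is regenerative, and limit theorems follow from renewal theory. A typical geodesic is not expected to have such a structure. We show that it acquires one when its law is tilted by $e^{-\lambda T}$, however small $\lambda>0$ is.

The reason is Proposition \ref{gap} in Section \ref{sec:prelim}, by which the tilted geodesic outruns its untilted surroundings at a linear rate. It is proved by planting rare fast regions. Junk \cite{Junk} used rare favourable regions in a related way to bound the critical moment of directed polymers.

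Section \ref{sec:reg} constructs the barriers and the renewal decomposition. Its outline follows Ornstein--Zernike theory \cite{CI,IV}, with the difference that here a path counts only if it beats all its competitors, which is a condition on the entire environment. We also borrow Kesten's method of counting local modifications \cite{Pattern}, the search for a regeneration by repeated trials as in \cite{SZ}, and the random memory lengths of \cite{CFF,OV}. The three main theorems are proved in Sections \ref{sec:rate}, \ref{sec:prob} and \ref{sec:geo}. Three lemmas of a standard kind are proved in the Appendix.

\section{Preliminary results}\label{sec:prelim}

Below, $c$ and $C$ are positive constants that may change from line to line. They never depend on the paths under consideration.

\subsection{Correlation inequalities}

We often use the Harris inequality: nonnegative functions of independent random variables are positively correlated if they are all increasing or all decreasing. For disjoint paths there is an opposite inequality, a form of the one in \cite{BK}.

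\begin{lemma}\label{bk}
For $i=1,\ldots,k$, let $f_i(\gamma)=c_i(\gamma)e^{-\lambda_iT(\gamma)}$, where $c_i(\gamma)\ge0$ and $\lambda_i\ge0$ are nonrandom. Then
\[
E\sup\prod_{i=1}^kf_i(\gamma^i)\le\prod_{i=1}^kE\sup_\gamma f_i(\gamma),
\]
where the first supremum is over edge-disjoint paths $\gamma^1,\ldots,\gamma^k$.
\end{lemma}

\noindent The next lemma says that short random intervals rarely cover a long one.

\begin{lemma}\label{cover}
Let $U_1,\ldots,U_{n+1}$ be disjoint subfamilies of a family of independent random variables. For $1\le k\le l\le n$, let $E_{k,l}$ be a decreasing event determined by $U_k,\ldots,U_{l+1}$ such that
\[
\P(E_{k,l})\le\min\{1-c,\,Ce^{-c(l-k)}\}.
\]
Then the intervals $[k,l]$ for which $E_{k,l}$ occurs cover $\{1,\ldots,n\}$ with probability at most $C'e^{-c'n}$, where $c',C'>0$ depend only on $c$ and $C$.
\end{lemma}

\subsection{Scores}

For $h\in\R^d$ and $\lambda\ge0$, define the {\it score} of a path and the best score by
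\[
\sigma(\gamma):=h\cdot X(\gamma)-\lambda T(\gamma),\qquad S(x,y):=h\cdot(y-x)-\lambda T(x,y).
\]
Let $Z_\theta(x):=Ee^{\theta S(0,x)}$, $\theta\ge0$. Since $S$ is superadditive and decreasing in the weights, the Harris inequality gives
\begin{equation}\label{super}
Z_\theta(x+y)\ge Z_\theta(x)Z_\theta(y).
\end{equation}
Let
\[
K:=\{(h,\lambda):\ \lambda\ge0,\ Z_1(x)\le1\ \text{for all }x\},\qquad
I(\xi,\zeta):=\sup_{(h,\lambda)\in K}(h\cdot\xi-\lambda\zeta).
\]
The set $K$ is closed and convex and contains the origin. The function $I$ is convex and homogeneous of degree one. By (\ref{super}), $Z_1(x)\le Z_1(kx)^{1/k}$. Thus $(h,\lambda)\in K$ as soon as $Z_1(x)$ is bounded by a polynomial in $|x|$.

\begin{lemma}\label{dual}
Under {\bf A2}, $I(\xi,\zeta)>0$, and the supremum is attained at a point with $\lambda>0$ and $|h|_\infty>\lambda a$.
\end{lemma}

\begin{proof}
Choose $h_0$ such that $h_0\cdot\xi=\mu(\xi)$ and $h_0\cdot x\le\mu(x)$ for all $x$. Choose $\delta>0$ such that $(1-\delta)\mu(\xi)>\zeta$. For $h=\lambda(1-\delta)h_0$, (\ref{ld}) gives $Z_1(x)\le1+Ce^{\lambda\mu(x)-c|x|}$. Hence $(h,\lambda)\in K$ for small $\lambda$, and $I(\xi,\zeta)>0$.

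Taking unit vectors for $x$, we see that on $K$
\begin{equation}\label{hbound}
|h|_\infty\le-\ln Ee^{-\lambda\tau_e}.
\end{equation}
The right side is $\lambda a+o(\lambda)$ as $\lambda\to\infty$. Since $\zeta>a|\xi|$, the supremum is attained. At a maximizer, $|h|_\infty|\xi|>\lambda\zeta\ge\lambda a|\xi|$, and then $\lambda>0$ by (\ref{hbound}).
\end{proof}

\noindent From now on $(h,\lambda)$ is such a maximizer, and $b:=|h|_\infty$. The score of a single step is at most $b$. By (\ref{hbound}), $\P(\lambda\tau_e\ge b)>0$.

Jensen's inequality gives only $Z_{1/2}\le1$. The following proposition improves this to exponential decay.

\begin{proposition}\label{gap}
There exists $c_0>0$ such that
\begin{equation}\label{gapsum}
\sum_{x\in\Z^d}E\sup_{\gamma:\,0\to x}\exp\Big({\sigma(\gamma)\over2}+c_0|\gamma|\Big)<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta_*:=\max\{\theta:\theta(h,\lambda)\in K\}\ge1$. It is finite, because $b>\lambda a$, so that a single step has positive score with positive probability. Put
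\[
\delta:={\theta_*\over4(d+1)},\qquad\theta:=\theta_*-\delta,\qquad\theta':=\theta_*+\delta.
\]

{\bf Step 1: a rare event that almost pays for itself.} There is an $x$ with $Z_{\theta'}(x)>1$. Let $Y_i$ be the best score of a path from $ix$ to $(i+1)x$ inside $ix+Q_r$, where $r$ is so large that $Ee^{\theta'Y_0}>1$. By the Harris inequality, $Ee^{\theta'(Y_0+\cdots+Y_{k-1})}$ grows exponentially in $k$. The sum in the exponent is at most $kb|x|$. If its tail at every $t>0$ were below $e^{-\theta't}$, the expectation would be at most $1+\theta'kb|x|$. Hence, for some $k$ and $t>0$, the event
\[
B:=\{Y_0+\cdots+Y_{k-1}\ge t\}
\]
has probability at least $e^{-\theta't}$. It is decreasing, depends on finitely many edges and implies $S(0,x_*)\ge t$, where $x_*:=kx$.

For large $n$, let $j:=\lceil(d+1)\ln n/(\theta_*t)\rceil$. Let $B_u$ be the intersection of the translates of $B$ by $u+ix_*$, $0\le i<j$. On $B_u$ we have $S(u,u+jx_*)\ge jt$. Markov's inequality with $Z_{\theta_*}\le1$, and the Harris inequality, give respectively
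\begin{equation}\label{bonus}
\P(B_u)\le e^{-\theta_*jt}\le n^{-d-1},\qquad \P(B_u)e^{\theta jt}\ge e^{-2\delta jt}\ge cn^{-1/2}.
\end{equation}

{\bf Step 2: planting.} Let $m:=2d+1$ and let $N$ be the number of $u\in Q_{2mn}$ for which $B_u$ occurs. The event $B_u$ depends on edges within distance $C\ln n$ of $u$. Thus $N$ is a sum of at most $C(\ln n)^d$ binomial variables, whose means are bounded by (\ref{bonus}). It follows that $(EN^p)^{1/p}\le C_p(\ln n)^d$ for every $p\ge1$.

Given $y_1,\ldots,y_m\in Q_n$, put $z_0:=0$, $u_i:=z_{i-1}+y_i$ and $z_i:=u_i+jx_*$. For large $n$ all these points lie in $Q_{2mn}$. By superadditivity, the Harris inequality and (\ref{bonus}),
\[
E\big[e^{\theta S(0,z_m)};\,B_{u_1}\cap\cdots\cap B_{u_m}\big]\ge(cn^{-1/2})^m\prod_{i=1}^mZ_\theta(y_i).
\]
Sum over $y_1,\ldots,y_m$. Distinct choices give distinct sequences $u_1,\ldots,u_m$. By H\"older's inequality and $Z_{\theta_*}\le1$,
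\[
\Big(cn^{-1/2}\sum_{y\in Q_n}Z_\theta(y)\Big)^m\le\sum_{z\in Q_{2mn}}E\big[e^{\theta S(0,z)}N^m\big]\le Cn^d(\ln n)^{dm}.
\]
As $d/m<1/2$, we get $\sum_{y\in Q_n}Z_\theta(y)=o(n)$. Therefore, for some $\ell\ge1$,
\[
s:=\sum_{|y|_\infty=\ell}Z_\theta(y)<1.
\]

{\bf Step 3: exponential decay.} Cut $\Gamma(x)$ each time it first reaches $\ell^\infty$-distance $\ell$ from the previous cut. This can be done $\lfloor|x|_\infty/\ell\rfloor$ times. Summing over the cut points and applying Lemma \ref{bk}, with $Z_\theta\le1$ for the last part, gives $Z_\theta(x)\le s^{\lfloor|x|_\infty/\ell\rfloor}$. The function $\vartheta\mapsto\ln Z_\vartheta(x)$ is convex and vanishes at $0$, and $\theta>3/4$. Hence $Z_\vartheta(x)\le Ce^{-c|x|}$ uniformly in $\vartheta\in[1/4,3/4]$.

Finally, take $L$ from (\ref{peierls}). For a path from $0$ to $x$ and small $p>0$,
\[
{\sigma(\gamma)\over2}+p|\gamma|=p\big(|\gamma|-LT(\gamma)\big)+{pL\over\lambda}h\cdot x+(1-p)\vartheta\sigma(\gamma),\qquad\vartheta:={1/2-pL/\lambda\over1-p}.
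\]
By H\"older's inequality, the term in (\ref{gapsum}) with $c_0=p$ is at most $Ce^{pLb|x|/\lambda}Z_\vartheta(x)^{1-p}$. This is summable if $p$ is small.
\end{proof}

\noindent By Markov's inequality and translation invariance, for every vertex $z$ and every $m$,
\begin{equation}\label{long}
\P\big(\text{some path of length}\ge m\text{ starting or ending at }z\text{ has score}\ge-b\big)\le Ce^{-c_0m}.
\end{equation}
Also, $Z_{1/2}(x)\le Ce^{-c_0|x|}$, and (\ref{super}) removes the constant. Thus
\begin{equation}\label{positive}
\P\big(S(0,x)>0\big)\le Z_{1/2}(x)\le e^{-c_0|x|}.
\end{equation}

\subsection{Marked paths}

A {\it marked path} is a path with a nonnegative number, its mark, on each edge. Its time $T$ and score $\sigma$ are computed from the marks. Marked paths are identified up to translation, and $\alpha\beta$ denotes concatenation. Let $d\gamma$ be the measure that counts paths and gives the marks the law $F^{\otimes|\gamma|}$.

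Let $\eta$ be an i.i.d.\ environment with law $F$ on all the edges of $\Z^d$. Unmarked paths are timed and scored in $\eta$, and $T_\eta$ denotes their time. A {\it bypass} of a marked path $\gamma$ is a path $\pi$ from some $\gamma_i$ to some $\gamma_j$, $i<j$, which uses no edge of $\gamma$ and satisfies $T_\eta(\pi)<T(\gamma[i,j])$. Let $G(\gamma)$ be the event that $\gamma$ has no bypass. It is increasing in $\eta$. Let
\[
q(\gamma):=\P(G(\gamma)),\qquad\omega(d\gamma):=e^{\sigma(\gamma)}q(\gamma)\,d\gamma.
\]
Put the marks on the edges of $\gamma$ and use $\eta$ elsewhere. Then $\gamma$ is a fastest path between its ends exactly when $G(\gamma)$ occurs, since one of the excursions from $\gamma$ of a faster path must be a bypass. Hence the marked geodesic $\Gamma(x)$ has the law $q(\gamma)d\gamma$ on $\{X(\gamma)=x\}$, and
\begin{equation}\label{mass}
\omega\{X(\gamma)=x\}=Z_1(x)\le1,\qquad\omega\{|\gamma|\le N\}\le(2N+1)^d.
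\end{equation}

We shall also use that
\begin{equation}\label{sub}
G(\gamma)\subset G(\gamma')\quad\text{for every subpath $\gamma'$ of $\gamma$}.
\end{equation}
Indeed, let $\pi$ be a bypass of $\gamma'$ from $\gamma_i$ to $\gamma_j$. Stop it at its first visit to $\{\gamma_k:k\ge j\}$ and start it at its last earlier visit to $\{\gamma_k:k\le i\}$. What remains uses no edge of $\gamma$. Since weights and marks are nonnegative, it is a bypass of $\gamma$.

\section{Regenerativity of the tilted geodesic}\label{sec:reg}

\subsection{Nodes and barriers}

Fix $\e>0$ such that $\e\le c_0/2$ and $\e<b-\lambda a$.

\medskip\noindent{\bf Def.} A marked path $\gamma$ of length $N$ is {\it forward} if $\sigma(\gamma[0,j])>\e j$ for $0<j\le N$. It is {\it backward} if $\sigma(\gamma[i,N])>\e(N-i)$ for $0\le i<N$. It is a {\it block} if it is both and $N\ge1$. An index $0<k<N$ is a {\it node} if $\gamma[0,k]$ is backward and $\gamma[k,N]$ is forward.\medskip

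Let $\alpha$ be a backward path of length $N$ ending at a vertex $v$, and let $\beta$ be a forward path starting at $v$. Either may have length zero. For $i<N$ and $j>0$,
\begin{equation}\label{levels}
h\cdot(v-\alpha_i)>\lambda T(\alpha[i,N])+\e(N-i),\qquad h\cdot(\beta_j-v)>\lambda T(\beta[0,j])+\e j.
\end{equation}
Let $V^+:=\{z\in\Z^d:h\cdot z\ge h\cdot v\}$ and let $V^-$ be its complement. By (\ref{levels}), $\beta$ lies in $V^+$ and all vertices of $\alpha$ except $v$ lie in $V^-$. In particular, $\alpha\beta$ is self-avoiding.

An {\it entrance} is a vertex of $V^+$ with a neighbour in $V^-$. Let $r$ be a large constant. We say that $\eta$ has a {\it barrier} at $v$ if the following conditions hold:
\begin{description}
\item[B1] every path that starts at a vertex of $\alpha$ other than $v$ and has only its last vertex in $V^+$ has score at most $0$;
\item[B2] every step from $V^-$ to an entrance $z$ with $|z-v|\le r$ has score at most $0$;
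\item[B3] every path inside $V^+$ from an entrance $z$ to a vertex of $\beta$ has score at most $0$, and at most $-b$ if $|z-v|>r$.
\end{description}
These events are increasing. The event {\bf B3} depends only on the edges inside $V^+$, while {\bf B1} and {\bf B2} depend only on the other edges. Let $G^-(\alpha)$ be the event that $\alpha$ has no bypass inside $V^-$, and $G^+(\beta)$ the event that $\beta$ has no bypass inside $V^+$.

\begin{lemma}\label{barrier}
The constant $r$ can be chosen so that the probability of a barrier is at least $c>0$ for all $\alpha$ and $\beta$. If there is a barrier at $v$, then $G(\alpha\beta)$ occurs if and only if $G^-(\alpha)\cap G^+(\beta)$ does.
\end{lemma}

\begin{proof}
By (\ref{levels}), a path in {\bf B1} starting at $\alpha_{N-j}$, and a path in {\bf B3} ending at $\beta_j$, has a displacement $x$ with $|x|\ge\e j/b-1$. By (\ref{positive}) and the Harris inequality, {\bf B1} and the first requirement of {\bf B3} each have probability at least
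\[
\prod_{j\ge0}\ \prod_{x\ne0,\ |x|\ge\e j/b-1}\big(1-e^{-c_0|x|}\big)>0.
\]
A path to $\beta_j$ from an entrance $z$ with $|z-v|>r$ has length at least $\max\{r-j,\e j/b-1\}$. By (\ref{long}) we can fix $r$ so that these lengths are all positive and the second requirement of {\bf B3} has probability at least $1/2$. The event {\bf B2} concerns a bounded number of edges, and $\P(\lambda\tau_e\ge b)>0$. The first claim follows by the Harris inequality.

Clearly $G(\alpha\beta)\subset G^-(\alpha)\cap G^+(\beta)$. For the converse we show that, given a barrier, no bypass of $\alpha\beta$ meets both $V^-$ and $V^+$.

If a path starts at $\alpha_i\ne v$ and meets $V^+$, let $\pi'$ be its part up to the first vertex in $V^+$. If a path ends at $\beta_j$ and meets $V^-$, let $\pi''$ be its part from the last vertex in $V^-$. Both parts have score at most $0$, the first by {\bf B1} and the second by {\bf B2} and {\bf B3}. By (\ref{levels}),
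\[
T_\eta(\pi')>T(\alpha[i,N]),\qquad T_\eta(\pi'')>T(\beta[0,j]).
\]
This excludes such a bypass with both ends on $\alpha$ or both on $\beta$. Consider a path from $\alpha_i\ne v$ to $\beta_j$. If it enters $V^+$ more than once, then $\pi'$ and $\pi''$ are edge-disjoint and the two inequalities can be added. If it enters only once, its score is at most $0$ by {\bf B1} and {\bf B3}, whereas the part of $\alpha\beta$ with the same ends has positive score. In neither case is it a bypass.
\end{proof}

\begin{corollary}\label{compare}
Let $\alpha$ be backward and $\beta$ forward. Let $w$ be a marked path, possibly of length zero, such that $\alpha w\beta$ is self-avoiding and $h\cdot X(w)\ge0$. Then
\[
q(\alpha\beta)\ge c\,q(\alpha)q(\beta),\qquad q(\alpha w\beta)\le C\,q(\alpha)q(\beta).
\]
\end{corollary}

\begin{proof}
By Lemma \ref{barrier} and the Harris inequality, $q(\alpha\beta)\ge c\,\P(G^-(\alpha))\P(G^+(\beta))$. This gives the first bound. Taking one of the paths of length zero, it also gives $\P(G^-(\alpha))\le Cq(\alpha)$ and $\P(G^+(\beta))\le Cq(\beta)$.

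For the second bound, use the half-space $V^-$ at the end of $\alpha$ and the half-space $V^+$ at the start of $\beta$. They are disjoint, so $G^-(\alpha)$ and $G^+(\beta)$ are independent. By (\ref{sub}), both events contain $G(\alpha w\beta)$.
\end{proof}

\subsection{Exponential forgetting}

For a backward $\alpha$ and a forward $\beta$ with $q(\alpha)q(\beta)>0$, let
\[
g(\beta|\alpha):={q(\alpha\beta)\over q(\alpha)q(\beta)}.
\]
By Corollary \ref{compare}, $2c_1\le g\le C$ for some $c_1\in(0,1)$. We show next that $g$ forgets the distant part of $\alpha$.

\begin{proposition}\label{forget}
Let $\alpha$ be backward, let $\alpha'$ be forward and let $\beta$ be a concatenation of $n\ge1$ blocks, all with positive $q$. Then
\[
|g(\alpha'|\alpha\beta)-g(\alpha'|\beta)|\le\delta_n:=Ce^{-cn}.
\]
\end{proposition}

\begin{proof}
Place $\alpha\beta\alpha'$ in the lattice. Let $v_1,\ldots,v_n$ be the last vertices of the $n$ blocks and $V_1^+\supset\cdots\supset V_n^+$ their half-spaces. Take independent environments $\eta^1,\eta^2$ and let
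\[
{\cal A}:=\{\eta^1\in G(\alpha\beta\alpha'),\ \eta^2\in G(\beta)\},\qquad
{\cal A}':=\{\eta^1\in G(\alpha\beta),\ \eta^2\in G(\beta\alpha')\}.
\]
The ratio of the two values of $g$ is $\P({\cal A})/\P({\cal A}')$.

Barriers at $v_k$ will refer to the splitting of $\alpha\beta\alpha'$ at $v_k$; they are then barriers for the three shorter paths too. Let $\Phi_k$ exchange $\eta^1$ and $\eta^2$ on the edges inside $V_k^+$. This map preserves the measure and the event that both environments have a barrier at $v_k$. By Lemma \ref{barrier}, on that event it interchanges ${\cal A}$ and ${\cal A}'$. We need to select $k$ in a way that the exchange does not disturb.

Put $V_0^+:=\Z^d$ and $V_{n+1}^+:=\emptyset$. For $1\le s\le n+1$, let {\it slab} $s$ consist of the edges that are inside $V_{s-1}^+$ but not inside $V_s^+$. A {\it violation at $k$} is a path that contradicts {\bf B1}, {\bf B2} or {\bf B3} at $v_k$ in one of the two environments. In the first two cases its {\it span} is $[k',k]$, where $k'$ is the first slab it uses. In the third case its span is $[k,l]$, where $l+1$ is the last slab it uses.

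Search for a barrier as follows, starting at $k=1$. If {\bf B1} or {\bf B2} is violated at $k$, go to $k+1$. Otherwise, if {\bf B3} is violated at $k$, go to $l+1$, where $[k,l]$ is the shortest span of such a violation. Otherwise stop. The search fails if it reaches $n+1$. Whether it visits $k$ is determined by the slabs $1,\ldots,k$. Hence the event that it stops at $k$ is invariant under $\Phi_k$, and ${\cal A}$ and ${\cal A}'$ have equal probability on this event.

The search never jumps over an index that lies in no span, and it stops if it visits one. So it can fail only on the decreasing event $D$ that the spans cover $\{1,\ldots,n\}$. Since ${\cal A}$ and ${\cal A}'$ are increasing,
\[
|\P({\cal A})-\P({\cal A}')|\le\P(D)\max\{\P({\cal A}),\P({\cal A}')\}.
\]

It remains to bound $\P(D)$. Let $E_{k,l}$ be the event that some violation has span $[k,l]$. It is decreasing and depends on the slabs $k,\ldots,l+1$. It does not occur when both environments have barriers at $v_k$ and $v_l$, so $\P(E_{k,l})\le1-c$. Since $h\cdot(v_l-v_k)\ge\e(l-k)$, a violation with span $[k,l]$ has length at least $\e(l-k)/b-1$. This rules out {\bf B2} unless $l-k$ is bounded. Any other violation has score above $-b$ and has an end on $\alpha\beta\alpha'$. If that end is $j$ steps away from the splitting vertex, the length is also at least $\e j/b-1$. Summing (\ref{long}) over $j$ gives $\P(E_{k,l})\le Ce^{-c(l-k)}$. By Lemma \ref{cover}, $\P(D)\le Ce^{-cn}$. As $g$ is bounded, the claim follows.
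\end{proof}

\subsection{Frequency of nodes}

\begin{proposition}\label{nodes}
There exists $\delta>0$ such that
\[
\omega\{|\gamma|=N,\ \gamma\text{ has at most }\delta N\text{ nodes}\}\le Ce^{-cN}.
\]
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Let $Y_j:=\sigma(\gamma[0,j])-\e j$. Thus $k$ is a node if $Y_i<Y_k<Y_j$ for all $i<k<j$. Call an interval $[i,j]$ {\it slow} if $Y_j\le Y_i$, and {\it long} if $j-i\ge M$. The integer $M$ is chosen below.

{\bf Step 1: long slow intervals are rare.} Suppose that they cover more than $N/20$ edges of $\gamma$. Take every second interval of a minimal subcover, with the better parity. This gives edge-disjoint long slow subpaths $\pi^1,\ldots,\pi^k$ of total length at least $N/40$. Let $\chi^0,\ldots,\chi^k$ be the remaining subpaths, and let $c_2:=c_0/320$. Since $\sigma(\pi^i)\le\sigma(\pi^i)/2+c_0|\pi^i|/4$ and $2c_2N\le(c_0/4)\sum_i|\pi^i|$,
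\[
e^{\sigma(\gamma)+c_2N}\le\prod_{i=0}^ke^{\sigma(\chi^i)-c_2|\chi^i|}\ \prod_{i=1}^ke^{\sigma(\pi^i)/2+c_0|\pi^i|-c_0M/2}.
\]
Apply this to the geodesics from $0$, sum over $k$ and over the displacements of the subpaths, and use Lemma \ref{bk}. The $\omega$-measure of these paths is at most
\[
e^{-c_2N}\sum_{k\ge1}A_1^{k+1}\big(A_2e^{-c_0M/2}\big)^k,
\]
where $A_1:=\sum_xe^{-c_2|x|}$ and $A_2$ is the sum in (\ref{gapsum}). Fix $M$ so that the series converges.

{\bf Step 2: creating nodes by deletion.} Let $k:=\lfloor\delta N\rfloor$. Let ${\cal G}$ be the set of marked paths of length $N$ that have at most $k$ nodes and were not counted in Step 1. Let $\gamma\in{\cal G}$. At most $6N/20$ indices are within distance $2M$ of a long slow interval. Among the other indices we can therefore select, by a fixed rule, $m\ge N/(10M)$ that are at least $5M$ apart from each other and from $0$ and $N$.

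For a selected index $v$, let $u$ be the first maximizer of $Y$ on $[0,v]$ and let $u'$ be the last minimizer of $Y$ on $[v+M,N]$. Then $\gamma[0,u]$ is backward and $\gamma[u',N]$ is forward. The intervals $[u,v]$ and $[v+M,u']$ are slow, so they are not long. The interval $[u,u']$ is long, so it is not slow. Thus the {\it window} $w:=\gamma[u,u']$ satisfies $|w|\le3M$ and $h\cdot X(w)\ge\sigma(w)>0$.

Choose any $k$ of the selected indices and delete their windows:
\[
\gamma=\alpha^0w^1\alpha^1\cdots w^k\alpha^k,\qquad\gamma':=\alpha^0\alpha^1\cdots\alpha^k.
\]
Here $\alpha^0$ is backward, $\alpha^k$ is forward and the other $\alpha^i$ are blocks. Hence $\gamma'$ is self-avoiding and its $k$ junctions are nodes. Both bounds of Corollary \ref{compare}, each applied $k$ times, give $q(\gamma)\le C^kq(\gamma')$. Also, $\sigma(\gamma)\le\sigma(\gamma')+3Mbk$.

A node of $\gamma'$ at distance at least $M$ from all junctions is a node of $\gamma$. Otherwise it would be an end of a slow interval of $\gamma$ that leaves its subpath $\alpha^i$. That interval would be long and would come within $2M$ of a selected index. So $\gamma'$ has at most $4Mk$ nodes.

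The path $\gamma$ and the $k$ chosen indices can be recovered from $\gamma'$, its set of junctions and the deleted windows. There are at most $2^{4Mk}$ possible sets of junctions, and the possible windows have total $d\gamma$-measure at most $(2d)^{3M+1}$ each. By (\ref{mass}),
\[
\binom{m}{k}\,\omega({\cal G})\le C_1^k\,\omega\{|\gamma'|\le N\}\le C_1^k(2N+1)^d,
\]
where $C_1\ge1$ does not depend on $\delta$. Since $\binom{m}{k}\ge(10M\delta)^{-k}$, it suffices to take $\delta=1/(20MC_1)$.
\end{proof}

\subsection{The renewal decomposition}

For measures on marked paths, let $*$ denote the image of their product under concatenation. The main results rest on the following theorem.

\begin{theorem}\label{renewal}
There are finite measures $\rho_0,\rho_-,\rho,\rho_+$ on marked paths with the following properties:
\begin{description}
\item[R1] the measures $\rho_-$, $\rho$ and $\rho_+$ are nonzero and are carried by backward paths, blocks and forward paths respectively, and
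\[
\omega=\rho_0+\sum_{k\ge0}\rho_-*\rho^{*k}*\rho_+;
\]
\item[R2] for some $c>0$, $e^{c(|\gamma|+T(\gamma))}$ is integrable under all four measures;
\item[R3] $e^{i(u\cdot X+sT)}$ is $\rho$-a.e.\ constant only if $u\in2\pi\Z^d$ and $s=0$.
\end{description}
\end{theorem}

\begin{proof}
Cut a marked path at its $n$ nodes: $\gamma=\beta^0\cdots\beta^n$. If $n\ge1$, then $\beta^0$ is backward, $\beta^n$ is forward and the other pieces are blocks. All pieces have positive length and no nodes. Conversely, any such sequence concatenates to a path whose nodes are exactly the junctions. By Corollary \ref{compare}, $q(\gamma)>0$ if and only if $q(\beta^l)>0$ for all $l$, and we consider only such paths.

For $1\le j\le l\le n$, let $g_{l,j}:=g(\beta^l|\beta^{l-j}\cdots\beta^{l-1})$. Then
\[
q(\gamma)=\prod_{l=0}^nq(\beta^l)\prod_{l=1}^ng_{l,l}.
\]
Define $a_{l,0}:=c_1$, $a_{l,l}:=g_{l,l}$ and
\[
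a_{l,j}:=\max\{2c_1,\ g_{l,1}-\delta_1,\ \ldots,\ g_{l,j}-\delta_j\},\quad1\le j<l.
\]
By Proposition \ref{forget}, $a_{l,j}$ is nondecreasing in $j$, and $g_{l,l}-a_{l,j}\le2\delta_j$ for $j\ge1$. Let $\Delta_{l,0}:=c_1$ and $\Delta_{l,j}:=a_{l,j}-a_{l,j-1}$. These numbers are nonnegative and add up to $g_{l,l}$. Hence the density of $\omega$ at $\gamma$ is
\begin{equation}\label{expand}
\sum_{J_1,\ldots,J_n}\ \prod_{l=0}^ne^{\sigma(\beta^l)}q(\beta^l)\prod_{l=1}^n\Delta_{l,J_l},\qquad0\le J_l\le l.
\end{equation}

Say that a {\it renewal} occurs between $\beta^{k-1}$ and $\beta^k$ if $J_l\le l-k$ for all $l\ge k$. For $j<l$, the number $\Delta_{l,j}$ is a function of $\beta^{l-j},\ldots,\beta^l$ alone, and this function does not depend on $l$. So each term of (\ref{expand}) factorizes over the stretches into which the renewals cut $\gamma$.

Let $\rho_0$ be the part of $\omega$ given by the terms with no renewal. The first stretch has the measure $\rho_-$, the restriction of $\rho_0$ to backward paths of positive length. The last stretch $\beta^k\cdots\beta^n$ is a forward path. Its measure $\rho_+$ has the density $\sum\prod_{l=k}^ne^{\sigma(\beta^l)}q(\beta^l)\Delta_{l,J_l}$, where the sum is over those $J_l\le l-k$ that give no later renewal. Each intermediate stretch has the measure $\rho$, the restriction of $\rho_+$ to blocks. This gives the identity in {\bf R1}.

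Renumber a forward path so that it starts with $\beta^0$. This removes the factor $\Delta_{k,0}<1$ and does not decrease any other factor. Thus $\rho\le\rho_+\le\rho_0$ and $\rho_-\le\rho_0$, and it suffices to prove {\bf R2} for $\rho_0$.

For fixed $\gamma$, regard the $J_l$ as independent with $\P(J_l=j)=\Delta_{l,j}/g_{l,l}$. Apply Lemma \ref{cover} with $U_l=\{-J_l\}$ and $E_{k,l}=\{J_l>l-k\}$. It shows that the probability of no renewal is at most $Ce^{-cn}$. By Proposition \ref{nodes} and (\ref{mass}), $\rho_0\{|\gamma|=N\}\le Ce^{-cN}$. Let $\sigma^-$ be the negative part of $\sigma$. Then $\lambda T\le b|\gamma|+\sigma^-$ and
\[
\int e^{\sigma^-/2}d\rho_0\le\int d\rho_0+\sum_xZ_{1/2}(x)<\infty.
\]
Now {\bf R2} follows by the Cauchy--Schwarz inequality.

Since $\Delta_{l,1}\ge c_1$, the measures $\rho$ and $\omega$ have the same null sets among blocks. Let $e$ be a lattice unit vector with $h\cdot e=b$. Choose $a'>a$ such that $b-\lambda a'>\e$ and $\P(\tau_e>a')>0$, and consider paths whose marks are below $a'$. Any number of steps $e$ form a block. If $e'\perp e$ is a lattice unit vector and $k$ is large, so do $k$ steps $e$, one step $e'$ and $k$ more steps $e$. These blocks have $q>0$, because they have no bypass when $\eta>a'$ on a large box around them. The single step shows that $\rho_-$, $\rho$ and $\rho_+$ are nonzero.

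Suppose that $e^{i(u\cdot X+sT)}$ is $\rho$-a.e.\ constant. The single step and {\bf A1} give $s=0$. Comparing one step with two gives $u\cdot e\in2\pi\Z$. The blocks containing $e'$ then give $u\cdot e'\in2\pi\Z$. This proves {\bf R3}.
\end{proof}

\section{Analyticity of the rate function}\label{sec:rate}

By {\bf R2}, the function
\[
\Psi(u,l):=\int e^{u\cdot X-lT}d\rho,\qquad(u,l)\in\R^d\times\R,
\]
is analytic near the origin. It describes $K$ near $(h,\lambda)$.

\begin{lemma}\label{local}
For small $(u,l)$, the point $(h+u,\lambda+l)$ belongs to $K$ if and only if $\Psi(u,l)\le1$. Moreover, $\rho$ is a probability measure.
\end{lemma}

\begin{proof}
The function $Z_1$ for the parameters $(h+u,\lambda+l)$ is
\[
Z'(x)=\int_{\{X=x\}}e^{u\cdot X-lT}d\omega.
\]
A path in the $k$-th term of {\bf R1} has $h\cdot X>\e k$, so only $k\le b|x|/\e$ contribute to $Z'(x)$. If $\Psi(u,l)\le1$, then $Z'(x)\le C(1+|x|)$ by {\bf R2}, and the point is in $K$.

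If $\Psi(u,l)>1$, then $\int e^{u\cdot X-lT-c|\gamma|}d\rho>1$ for some $c>0$. By {\bf R1}, $\sum_xe^{-c|x|}Z'(x)=\infty$, and the point is not in $K$.

Since $(h,\lambda)$ maximizes a nonzero linear function on $K$, it is a boundary point of $K$. Hence $\Psi(0,0)=1$.
\end{proof}

\noindent Let $m=(m_X,m_T)$ be the mean and $\Sigma$ the covariance matrix of $(X,T)$ under $\rho$. Clearly $m_T>0$, and $\Sigma$ is nonsingular by {\bf R3}. We can now prove the first main result.

\begin{theorem}\label{main1}
Assume {\bf A1}. On ${\cal D}$ the function $I$ is positive and real analytic, $\partial_\zeta I<0$, and $D_\xi^2I$ is positive definite. The full Hessian of $I$ at $(\xi,\zeta)$ vanishes only in the direction $(\xi,\zeta)$. In particular, $\partial_\zeta^2I>0$.
\end{theorem}

\begin{proof}
Positivity is in Lemma \ref{dual}. Since $\partial_l\Psi(0,0)=-m_T<0$, near the origin the set $\{\Psi\le1\}$ has the form $\{l\ge\psi(u)\}$, where $\psi$ is analytic and $\psi(0)=0$. Differentiating $\Psi(u,\psi(u))=1$ gives
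\[
\nabla\psi(0)={m_X\over m_T},\qquad D^2\psi(0)={1\over m_T}{\rm Cov}_\rho\Big(X-{m_X\over m_T}T\Big).
\]
The last matrix is positive definite. By the choice of $(h,\lambda)$, the function $u\cdot\xi-\psi(u)\zeta$ has a maximum at $u=0$. Hence
\begin{equation}\label{drift}
m_X/m_T=\xi/\zeta.
\end{equation}

For $(\xi',\zeta')$ near $(\xi,\zeta)$, the equation $\nabla\psi(u)=\xi'/\zeta'$ has a small solution $u$, which is analytic in $(\xi',\zeta')$. The point $(h+u,\lambda+\psi(u))$ is a local maximizer in the definition of $I(\xi',\zeta')$. As $K$ is convex, it is a global one. Thus
\[
I(\xi',\zeta')=(h+u)\cdot\xi'-(\lambda+\psi(u))\zeta'
\]
is analytic, with gradient $(h+u,-\lambda-\psi(u))$. In particular,
\begin{equation}\label{hess}
\nabla I(\xi,\zeta)=(h,-\lambda),\qquad\big(D_\xi^2I(\xi,\zeta)\big)^{-1}={\zeta\over m_T}{\rm Cov}_\rho\Big(X-{\xi\over\zeta}T\Big).
\end{equation}
The full Hessian is positive semidefinite and has rank at least $d$. By homogeneity, its kernel contains $(\xi,\zeta)$. Since $\xi\ne0$, the last claims follow.
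\end{proof}

\section{Convergence of the rescaled probability}\label{sec:prob}

Let $\gamma^1,\gamma^2,\ldots$ be i.i.d.\ blocks with law $\rho$, and let $W_k:=\sum_{i\le k}(X(\gamma^i),T(\gamma^i))$. This is a random walk on $\Z^d\times\R$ with mean $m$ and covariance matrix $\Sigma$. Let $f(y,s):=e^{\lambda s}$ if $y=0$ and $s\le0$, and $f(y,s):=0$ otherwise. Define
\[
U(w):=\sum_{k\ge0}Ef(W_k-w),\qquad w\in\Z^d\times\R.
\]
If $U(w)>0$, let $\P_w$ be the law of the finite sequence $(\gamma^1,\ldots,\gamma^k)$, of random length $k$, obtained by weighting with $f(W_k-w)/U(w)$. Let $\varphi$ be the centered Gaussian density with covariance matrix $\Sigma$. The next lemma is a consequence of the local limit theorem and is proved in the Appendix.

\begin{lemma}\label{walk}
For all $w$, $U(w)\le C(1+|w|)^{-d/2}$. If $N\to\infty$ and $w-Nm$ stays bounded, then
\[
N^{d/2}U(w)\to{1\over\lambda}\int_\R\varphi(sm)\,ds.
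\]
In this case, under $\P_w$, $k/N\to1$ in probability, and the process
\[
N^{-1/2}\big(W_{\lfloor sk\rfloor}-sW_k\big),\quad0\le s\le1,
\]
converges in law, in the uniform topology, to a Brownian bridge with covariance matrix $\Sigma$.
\end{lemma}

\begin{theorem}\label{main2}
Assume {\bf A1} and {\bf A2}. There exists $\kappa=\kappa(\xi,\zeta)\in(0,\infty)$ such that for all sequences satisfying (\ref{seq}),
\[
n^{d/2}e^{I(x_n,t_n)}\,\P\big(T(0,x_n)\le t_n\big)\to\kappa.
\]
\end{theorem}

\begin{proof}
Let $w_n:=(x_n,t_n)$ and write $W(\gamma):=(X(\gamma),T(\gamma))$. By the definition of $\omega$,
\begin{equation}\label{tilt}
\P\big(\Gamma(x_n)\in d\gamma,\ T(0,x_n)\le t_n\big)=e^{-(h\cdot x_n-\lambda t_n)}f\big(W(\gamma)-w_n\big)\,\omega(d\gamma).
\end{equation}
By homogeneity, Theorem \ref{main1} and (\ref{hess}), $I(x_n,t_n)=h\cdot x_n-\lambda t_n+O(1/n)$.

Insert {\bf R1} into the integral of $f(W(\gamma)-w_n)$. By {\bf R2}, the measure $\rho_0$ contributes $O(e^{-cn})$. The rest is
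\begin{equation}\label{mixture}
\iint U\big(w_n-W(\alpha)-W(\alpha')\big)\,\rho_-(d\alpha)\rho_+(d\alpha').
\end{equation}
Put $N:=n\zeta/m_T$. By (\ref{drift}), $w_n-Nm$ is bounded. By Lemma \ref{walk}, the integrand multiplied by $N^{d/2}$ converges to a positive constant and is at most $C(1+|W(\alpha)|+|W(\alpha')|)^{d/2}$. By {\bf R2} and dominated convergence, the theorem holds with
\[
\kappa={1\over\lambda}\Big({m_T\over\zeta}\Big)^{d/2}\int d\rho_-\int d\rho_+\int_\R\varphi(sm)\,ds.
\]
\end{proof}

\noindent{\bf Remark.} Replace $t_n$ by $t_n-s$ in the theorem. It follows that, given $T(0,x_n)\le t_n$, the undershoot $t_n-T(0,x_n)$ is asymptotically exponential with rate $\lambda=-\partial_\zeta I(\xi,\zeta)$.

\section{Convergence of the geodesic}\label{sec:geo}

Travel along $\Gamma(x_n)$, crossing each edge $e$ at constant speed in time $\tau_e$. For $0\le s\le1$, let $\Gamma_n(s)\in\R^d$ be the position at time $sT(0,x_n)$.

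\begin{theorem}\label{main3}
Assume {\bf A1}, {\bf A2} and (\ref{seq}). Conditionally on $T(0,x_n)\le t_n$, the process
\[
{\Gamma_n(s)-sx_n\over\sqrt n},\quad0\le s\le1,
\]
converges in law in $C([0,1],\R^d)$ to a Brownian bridge with covariance matrix $\big(D_\xi^2I(\xi,\zeta)\big)^{-1}$.
\end{theorem}

\begin{proof}
By (\ref{tilt}), up to an exponentially small error in total variation the conditioned geodesic is $\alpha\gamma^1\cdots\gamma^k\alpha'$. Here $(\alpha,\alpha')$ is distributed according to the normalized measure in (\ref{mixture}). Given $(\alpha,\alpha')$, the blocks have the law $\P_w$ with $w=w_n-W(\alpha)-W(\alpha')$. By the proof of Theorem \ref{main2}, the law of $(\alpha,\alpha')$ converges in total variation. So it suffices to consider fixed $\alpha$ and $\alpha'$.

Again let $N=n\zeta/m_T$. The normalizing constant $U(w)$ is of polynomial order, and $\P_w(k>2N)\to0$. Therefore {\bf R2} and the exponential decay of $f$ imply that, with $\P_w$-probability tending to one,
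\begin{equation}\label{small}
\max_{i\le k}\big(|\gamma^i|+T(\gamma^i)\big)\le(\ln n)^2,\qquad|W_k-w|\le(\ln n)^2.
\end{equation}

Let $\Pi(x,t):=x-t\xi/\zeta$. Since $\Pi(w)$ is bounded, (\ref{small}) shows that $\Pi(W_k)$ and $\Pi(x_n,T(0,x_n))$ are $o(\sqrt n)$. By Lemma \ref{walk} and (\ref{hess}), the process $\Pi(W_{\lfloor sk\rfloor})/\sqrt n$ converges to the Brownian bridge of the theorem.

The same lemma shows that the time coordinate of $W_{\lfloor sk\rfloor}/n$ tends to $s\zeta$ in probability, uniformly in $s$. Let $k(s)$ be the number of blocks completed by time $sT(0,x_n)$. It follows that $k(s)/k\to s$ in probability, uniformly in $s$. As the limit process is continuous, $\Pi(W_{k(s)})/\sqrt n$ converges to the same bridge. Finally, by (\ref{small}), uniformly in $s$,
\[
\Gamma_n(s)-sx_n=\Pi\big(\Gamma_n(s),sT(0,x_n)\big)-s\,\Pi\big(x_n,T(0,x_n)\big)=\Pi(W_{k(s)})+O\big((\ln n)^2\big).
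\]
\end{proof}

\noindent{\bf Remark.} Our constants are not uniform as $\zeta\uparrow\mu(\xi)$. The theorems therefore say nothing about the curvature of the limit shape or the fluctuations of unconditioned geodesics. We have also not treated weight distributions with atoms, for which geodesics need not be unique.

\appendix
\section{Proofs of Lemma \ref{bk}, Lemma \ref{cover} and Lemma \ref{walk}}

\subsection{Proof of Lemma \ref{bk}}

\begin{proof}
By monotone convergence we may assume that finitely many paths are involved. Take one edge $e$ at a time and replace $\tau_e$ by $k$ independent copies, the $i$-th of which is used in $f_i$. At most one of the disjoint paths contains $e$. So, given all other variables, the supremum before the replacement has the form
\[
\max\{A_0,\ A_1e^{-\lambda_1\tau_e},\ \ldots,\ A_ke^{-\lambda_k\tau_e}\}.
\]
For $s\ge A_0$, it is at most $s$ with probability $\min_i\P(A_ie^{-\lambda_i\tau_e}\le s)$. After the replacement the minimum becomes a product, so the expectation does not decrease. When all edges have been treated, the $k$ environments are independent. Dropping the disjointness completes the proof.
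\end{proof}

\subsection{Proof of Lemma \ref{cover}}

\begin{proof}
Call $[k,l]$ present if $E_{k,l}$ occurs, and long if $l-k\ge M$. Let $H_k$ be the event that every present interval containing $k$ is long. By the Harris inequality,
\[
\P(H_k)\ge\prod_{j\ge0}\big(1-\min\{1-c,Ce^{-cj}\}\big)^{j+1}=:2p>0,
\]
whatever $M$ is. The events $H_k$ are independent within each residue class modulo $2M+1$. By Hoeffding's inequality, at least $pn$ of them occur, except with exponentially small probability.

If this happens and all of $\{1,\ldots,n\}$ is covered, then long present intervals cover at least $pn$ points. Choose among them greedily, longest first, so that the chosen intervals are at distance at least two from each other. The chosen intervals contain at least $pn/3$ points in total. Events attached to intervals separated in this way are independent. By a union bound, such a family is present with probability at most
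\[
e^{-cpn/6}\Big(1+\sum_{j\ge M}Ce^{-cj}e^{c(j+1)/2}\Big)^n.
\]
This is at most $e^{-cpn/12}$ if $M$ is large.
\end{proof}

\subsection{Proof of Lemma \ref{walk}}

\begin{proof}
We use Stone's local limit theorem \cite{Stone}. For a random walk on $\Z^d\times\R$ that has finite variance and satisfies {\bf R3}, it states that for every $\delta>0$
\[
k^{(d+1)/2}\,\P\big(W_k-w\in\{0\}\times[0,\delta)\big)-\delta\,\varphi\Big({w-km\over\sqrt k}\Big)\to0
\]
as $k\to\infty$, uniformly in $w\in\Z^d\times\R$. Approximating $f$ from above and below by step functions, we get, again uniformly,
\begin{equation}\label{llt}
k^{(d+1)/2}Ef(W_k-w)={1\over\lambda}\varphi\Big({w-km\over\sqrt k}\Big)+o(1).
\end{equation}

By {\bf R2}, $\P(|W_k-km|\ge y\sqrt k)\le Ce^{-cy}$ for all $k\ge1$ and $y\ge0$. If $W_k-w\in\{0\}\times[0,1)$, then one half of the walk deviates from its mean by at least $(|w-km|-1)/2$. Given that half, the other must fall into a prescribed unit cell. Apply the tail bound to the former and the local limit theorem to the latter, and sum over the cells. This gives
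\[
Ef(W_k-w)\le Ck^{-(d+1)/2}\exp\big(-c|w-km|/\sqrt k\big),\quad k\ge1.
\]
Summing over $k$, and using $f(-w)\le e^{-\lambda|w|}$, yields the bound on $U$. The same estimate shows that when $w-Nm$ is bounded, the terms with $|k-N|>R\sqrt N$ contribute at most $\delta_RN^{-d/2}$ for large $N$, where $\delta_R\to0$ as $R\to\infty$. By (\ref{llt}), the other terms form a Riemann sum for $\lambda^{-1}N^{-d/2}\int_{-R}^R\varphi(sm)ds$. This proves the limit of $N^{d/2}U(w)$ and the tightness of $(k-N)/\sqrt N$ under $\P_w$.

It is now enough to prove the last claim given $k$, along sequences with $(w-km)/\sqrt k\to z$. Fix $s<1$ and let $j:=\lfloor sk\rfloor$. By (\ref{llt}), the law of $(W_0,\ldots,W_j)$ has the density
\[
{(1-s)^{-(d+1)/2}\over\varphi(z)}\,\varphi\Big({z-(W_j-jm)/\sqrt k\over\sqrt{1-s}}\Big)+o(1)
\]
with respect to the law of the free walk, with a uniform error term. By Donsker's theorem, the centered and rescaled walk converges on $[0,s]$ to Brownian motion with covariance matrix $\Sigma$ conditioned to be at $z$ at time one. The weight $f(W_k-w)$ is invariant under reversing the order of the increments, so the same argument gives tightness near time one. Hence the convergence holds on $[0,1]$. Subtracting the linear interpolation between the endpoints gives the claim.
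\end{proof}

\end{document}
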